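# High-SNR Optimality of the FCC, $E_8$, and Leech Lattices with Applications to Crystallization

Claude

*Autonomous unpublished manuscript*

**Abstract.** The channel coding problem asks which constellation of a given density in $\mathbb R^n$ has the smallest symbol-error probability (SEP) in white Gaussian noise. It is solved here in dimensions 3, 8, and 24 for every signal-to-noise ratio (SNR) above a finite threshold. The face-centered cubic (FCC), $E_8$, and Leech lattices are shown to be exactly optimal among all constellations, and all periodic optimizers are identified. In dimensions 8 and 24, these lattices also minimize the conditional entropy of the input given the output. Each cost is reduced to a sum over pairs of points near the minimum Euclidean distance (MED), which is then bounded by a stable form of the sphere-packing theorems. The method is also applied to the crystallization problem in three dimensions. The FCC lattice is proved to be a ground state of the Gaussian core model at all sufficiently low densities, and of the Riesz gas for all sufficiently large exponents.

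## I. Introduction

This paper concerns the $n$-dimensional Gaussian channel
$$Y=\sqrt\rho\,X+Z\tag{1}$$
where $Z$ is a standard Gaussian vector independent of $X$, and $\rho>0$ measures the SNR. As in Poltyrev [2], the input is taken from an infinite constellation of prescribed density. Minimizing the SEP is the channel coding problem, whose lattice version is posed in [3, Ch. 3]. Equal spacing is optimal on the line, and Fejes Tóth's moment theorem [4] shows that the hexagonal lattice is optimal in the plane. For $n\ge3$ there are bounds [5], [6], but we know of no constellation that has been proved optimal at any finite SNR.

The limit $\rho\to\infty$ leads to sphere packing, which is solved in dimensions 3, 8, and 24 [7]–[9], with stability estimates in the last two [10]. This determines the exponent of the best SEP. It does not determine the best constellation at a finite SNR, where some distances may be shortened in order to lengthen others. The universal optimality of the $E_8$ and Leech lattices [11] shows that they minimize the union bound, but that is only an upper bound on the SEP.

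Our starting point is the method of Alvarado, Brännström, Agrell, and Koch [1]. For a fixed scalar constellation, they showed that the conditional entropy, the minimum mean-square error, and the SEP are asymptotically sums over the pairs at MED. Each term comes from a thin layer around one decision boundary. An optimality question thereby becomes an inequality about such pairs, which is how they proved the optimality of Gray labelings.

In this paper, the same reduction is used with the constellation as the unknown. To obtain exact optimality, we control the remainder uniformly and to second order in the deviation from the optimum. We also prove a pair inequality for constellations whose balls may overlap slightly. Together, these solve the channel coding problem for $n=3,8,24$ and all large $\rho$.

The argument also applies to the crystallization conjecture [12]. In $\mathbb R^3$, the FCC lattice is expected to minimize the Gaussian pair energy at low density [13] and the Riesz energy for exponents above $3/2$ [14]. Comparisons among lattices are studied in [15], [16]. Among arbitrary configurations, Theil [17] proved crystallization for a class of planar pair potentials. Flatley and Theil [18] obtained the FCC lattice after adding a three-body term, and Sütő [19] treated band-limited potentials, whose ground states are highly degenerate. We prove the Gaussian conjecture for all sufficiently low densities and the Riesz conjecture for all sufficiently large exponents. We are not aware of an earlier proof for any density or exponent.

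Section II sets up the model, Section III contains the coding theorems, and Section IV treats crystallization. Section V concludes, and the longer proofs are in the appendices.

## II. Preliminaries

### A. Notation Convention

The closed ball of radius $r$ about the origin is $B_r$, logarithms are natural, and $Q$ is the Gaussian tail function. The Fourier transform has kernel $e^{-2\pi i\langle x,\xi\rangle}$. Unless stated otherwise, $C$ and the constants in $O(\cdot)$ depend only on $n$ and on a radius $R$, when one has been fixed.

A periodic constellation has $N$ points in a period of volume $V$. The sum $\sum_x$ runs over these $N$ points, whereas inner sums run over the whole constellation.

### B. Model

A *constellation* is a nonempty, locally finite set $\mathcal X\subset\mathbb R^n$ of equally likely points. Let $\Omega(x)$ be the Voronoi cell of $x$, and put
$$\varphi(z)=(\rho/2\pi)^{n/2}e^{-\rho|z|^2/2},\qquad L(y)=e^{\sqrt\rho\langle Z,y\rangle-\rho|y|^2/2}.$$
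The contributions of $x$ to the SEP and to the conditional entropy are
$$S(x)=1-\int_{\Omega(x)}\varphi(z-x)\,dz\tag{2}$$
$$H(x)=\mathbb E\log\Big(1+\sum_{y\ne x}L(y-x)\Big).\tag{3}$$
Both are *costs*: nonnegative, isometry-invariant functions $E(x)$ that do not increase when other points are removed. With $\mathcal X_\ell=\mathcal X\cap[-\ell/2,\ell/2]^n$, the density is $\lim|\mathcal X_\ell|/\ell^n$ and the average cost is
$$\bar E(\mathcal X)=\liminf_{\ell\to\infty}\frac1{|\mathcal X_\ell|}\sum_{x\in\mathcal X_\ell}E(x).\tag{4}$$

Throughout, $n\in\{3,8,24\}$, and $\Lambda$ is the following lattice, scaled to MED 1. The cost of each of its points is denoted by $E_\Lambda$.

| $n$ | $\Lambda$ | Covolume $V_\Lambda$ | Kissing number $\tau$ |
|---|---|---|---|
| 3 | FCC | $2^{-1/2}$ | 12 |
| 8 | $E_8$ | $2^{-4}$ | 240 |
| 24 | Leech | $2^{-24}$ | 196560 |

The set $\mathcal M$ of minimal vectors generates $\Lambda$. The automorphism group $\mathcal G$ acts transitively on $\mathcal M$ and irreducibly on $\mathbb R^n$ [3].

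For $n=8,24$, a constellation is *ideal* if it is congruent to $\Lambda$. For $n=3$, it is ideal if it is a Barlow packing, that is, a close packing of hexagonal layers with MED 1. Ideal constellations have density $1/V_\Lambda$, covering radius $1/\sqrt2$, and no distances in $(1,\sqrt{3/2})$.

In a Barlow packing, the twelve neighbors of a point form either the FCC pattern or the hexagonal close-packed (HCP) pattern. Conversely, a packing with one of these patterns at every point is a Barlow packing [20, Sec. 1.3]. Its points are the vertices of a face-to-face tiling by regular tetrahedra and octahedra. Each vertex lies in eight tetrahedra and six octahedra, and each edge lies in two of each.

*Example 1:* An FCC point has a rhombic dodecahedron as its Voronoi cell. Cut this cell along the layer plane and replace one half by the mirror image of the other. The result is the cell of an HCP point. A radial function has the same integral over both cells, so all Barlow packings have SEP $S_\Lambda$.

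Call $\mathcal X$ *separated* if its MED is at least $0.99$. Points with $0<|x-y|<1.1$ form a *bond*, written $y\sim x$, with *strain* $s_{xy}=|x-y|-1$. The deviation from an ideal constellation near $x$ is
$$\delta_r(x)=\min\Big\{1,\ \min_P\max_{v\in P\cap B_r}\operatorname{dist}(x+v,\mathcal X)\Big\}\tag{5}$$
where $P$ ranges over ideal constellations containing $0$. Restricting $P$ to orthogonal images of $\Lambda$ defines $\delta_r^*(x)$. The two agree for $n=8,24$.

We fix a sufficiently small $\epsilon_0\le10^{-3}$, depending only on $n$. Suppose that $\mathcal X$ is separated and $\delta_r(x)\le\epsilon_0$. Then each $x+v$ in (5) has a unique nearest point of $\mathcal X$, its *partner*. By the covering radius, every point of $\mathcal X$ within $r-1$ of $x$ is a partner. For periodic constellations we write
$$\Sigma=\sum_x\sum_{y\sim x}s_{xy},\qquad\Delta_r=\sum_x\delta_r(x)^2,\qquad\Delta_r^*=\sum_x\delta_r^*(x)^2.\tag{6}$$
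A separated constellation with $\Delta_3=0$ is ideal. For $n=3$ this is the converse just quoted. For $n=8,24$, bonded points determine the same lattice.

## III. High-SNR Optimality

### A. Optimality for the SEP and the Conditional Entropy

**Theorem 1.** Let $n\in\{3,8,24\}$. There is a finite $\rho_0$ such that, for all $\rho\ge\rho_0$, every constellation of density $1/V_\Lambda$ satisfies
$$\bar S(\mathcal X)\ge S_\Lambda .$$
A periodic constellation of this density attains equality if and only if it is ideal.

*Proof:* See Appendix D. ∎

**Theorem 2.** For $n\in\{8,24\}$, Theorem 1 also holds with $H$ in place of $S$.

*Proof:* See Appendix E. ∎

Both theorems rest on the following inequality. Put $\kappa=nV_\Lambda/\tau$ and
$$\Phi(s)=\begin{cases}\kappa s-Ks^2,&s\le\kappa/K\\0,&s>\kappa/K.\end{cases}\tag{7}$$

**Theorem 3.** For every $R\ge3$ there are $K,c>0$ and $\eta\in(0,0.01]$ such that every periodic constellation with MED at least $1-\eta$ satisfies
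$$V-NV_\Lambda\ \ge\ \sum_x\sum_{y\sim x}\Phi(s_{xy})+c\,\Delta_R.\tag{8}$$

*Proof:* See Appendices A and B. ∎

The next theorem converts a reduction to pairs into exact optimality.

**Theorem 4.** Let a cost $E$ and a convex function $q:[0.99,1.1]\to[0,\infty)$ depend on a parameter $\alpha\to\infty$, with $a=-q'(1)>0$. Assume the following.

(a) $q(1)=o(a)$ and $E_\Lambda=o(a)$. Moreover, $q''(r)\ge c_0\alpha a$ for $|r-1|\le1/\alpha$, with a constant $c_0>0$.

(b) For each fixed $\eta>0$, $E(x)/a\to\infty$ uniformly over points that have another point within distance $1-\eta$.

(c) For some fixed $R\ge3$ and some $\beta=o(a)$, uniformly over separated periodic constellations,
$$\sum_x(E(x)-E_\Lambda)\ge\sum_x\Big(\sum_{y\sim x}q(|x-y|)-\tau q(1)\Big)-\beta\Sigma-o(a)\Delta_R.\tag{9}$$

Put $p=(a+\beta)/\kappa$. Then, for all large $\alpha$, every periodic constellation satisfies
$$\sum_x(E(x)-E_\Lambda)+p\,(V-NV_\Lambda)\ge0,\tag{10}$$
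with equality only if it is ideal.

*Proof:* Take $K,c,\eta$ from Theorem 3. For large $\alpha$ we have $a/2\le p\kappa\le2a$. Fix $\epsilon=\min\{\epsilon_0,\kappa/K,c_0\kappa/(4K)\}$.

First suppose that the MED is at least $1-\eta$. By (8) and (9), the left side of (10) is at least $\sum_xT(x)+(cp-o(a))\Delta_R$, where
$$T(x)=\sum_{y\sim x}\big[q(1+s_{xy})-\beta s_{xy}+p\Phi(s_{xy})\big]-\tau q(1).$$

If $\delta_R(x)\le\epsilon$, then $x$ has $\tau$ bonds, each with $|s|\le\epsilon$. Each contributes $q(1+s)-q(1)+as-pKs^2$ to $T(x)$. Convexity and (a) give
$$q(1+s)-q(1)+as\ge\tfrac12c_0a\min\{\alpha s^2,|s|\}\ge pKs^2$$
for $\alpha\ge1/\epsilon$. Hence $T(x)\ge0$.

If $\delta_R(x)>\epsilon$, use $q\ge0$ and $\Phi\ge-(\kappa+K)\eta$. After decreasing $\eta$, independently of $\alpha$, we obtain $T(x)\ge-cp\epsilon^2/4$ for large $\alpha$. The left side of (10) is therefore at least $cp\Delta_R/2$.

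In general, remove all points that have another point closer than $1-\eta$. Each contributes $E(x)-E_\Lambda-pV_\Lambda>0$ to (10), by (a) and (b). Removal does not increase the other costs, and the remaining set is either empty or covered by the first case. Equality forces that nothing was removed and that $\Delta_R=0$. ∎

The restriction to periodic constellations is easily lifted.

**Lemma 5.** Let $E$ satisfy (10). Suppose that $E=S$, or that adding a point $y$ with $|x-y|\ge1$ increases $E(x)$ by at most a constant times $|x-y|^{-2n-1}$. Let $\mathcal F_\ell$ be finite constellations in cubes of side $\ell\to\infty$, with $|\mathcal F_\ell|/\ell^n\to1/V_\Lambda$. Then
$$\liminf\frac1{|\mathcal F_\ell|}\sum_{x\in\mathcal F_\ell}E(x)\ge E_\Lambda.\tag{11}$$
In particular, $\bar E(\mathcal X)\ge E_\Lambda$ for every $\mathcal X$ of density $1/V_\Lambda$.

*Proof:* Repeat $\mathcal F_\ell$ with period $\ell+\sqrt\ell$. The copy with index $k\in\mathbb Z^n\setminus\{0\}$ is at distance at least $\sqrt\ell\,|k|_\infty$ from the original. Each cost increases by at most $\Pr\{|Z|\ge\sqrt{\rho\ell}/2\}$ in the first case, and by a constant times $\ell^{-1/2}$ in the second. Since $V/N\to V_\Lambda$, (10) gives (11). For the last claim, take $\mathcal F_\ell=\mathcal X_\ell$. ∎

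### B. Discussion and Examples

Appendices D and E show that the optimal values behave as
$$S_\Lambda\sim\tau Q(\sqrt\rho/2),\qquad H_\Lambda\sim\pi\tau Q(\sqrt\rho/2).$$
Their ratio is the constant $\pi$ found in [1] for scalar constellations.

*Example 2:* A threshold is necessary when $n=3$. As $\rho\to0$, expanding (2) ranks lattices of equal density by the second moments of their Voronoi cells. The body-centered cubic lattice has a smaller second moment than the FCC lattice [3, Ch. 2], so it has a smaller SEP at low SNR.

*Remark 1:* The proof of Theorem 3 uses compactness and gives no numerical thresholds. For $n=3$, it relies on the computer-assisted local inequality of Hales and Ferguson [7], including its equality case.

## IV. Application: Crystallization in Three Dimensions

### A. Particle Model

Let $n=3$, and regard the points as particles with energies
$$E(x)=\sum_{y\ne x}W(|x-y|^2),\qquad W(t)=e^{-\alpha t}\quad\text{or}\quad W(t)=t^{-\alpha}.\tag{12}$$
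The first choice is the Gaussian core model. By scaling, large $\alpha$ at fixed density is equivalent to low density at fixed $\alpha$. The second choice is the Riesz gas with exponent $2\alpha$.

### B. Optimality of the FCC Lattice

Unlike the SEP, these energies distinguish among Barlow packings. An HCP layer creates pairs at squared distance $8/3$, whereas the FCC lattice has no squared distance between 2 and 3.

**Theorem 6.** There is a finite $\alpha_0$ such that, for $\alpha\ge\alpha_0$ and either potential in (12), every constellation in $\mathbb R^3$ of density $\sqrt2$ satisfies $\bar E(\mathcal X)\ge E_\Lambda$. A periodic constellation of this density attains equality if and only if it is congruent to the FCC lattice. The bound (11) holds as well.

*Proof:* See Appendix F. ∎

Let $\mathcal E_s(N)$ be the minimum of $\sum_{i\ne j}|x_i-x_j|^{-s}$ over $N$ points in the unit cube. For $s>3$, the limit $C_{s,3}=\lim\mathcal E_s(N)/N^{1+s/3}$ exists and governs minimal energies on rectifiable three-dimensional manifolds [21].

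**Corollary 7.** For all sufficiently large $s$,
$$C_{s,3}=2^{-s/6}\sum_{v\in\Lambda\setminus\{0\}}|v|^{-s}.\tag{13}$$

*Proof:* Rescale the cube to volume $NV_\Lambda$. The lower bound is (11), and portions of $\Lambda$ give the upper bound. ∎

## V. Conclusions

The reduction to pairs at MED, made uniform and combined with Theorem 3, yields exact optimizers at finite SNR. It settles the high-SNR channel coding problem in dimensions 3, 8, and 24, and it proves FCC crystallization for steep Gaussian and Riesz potentials. We have not obtained explicit thresholds or results below them. Nor have we determined the minimizer of the conditional entropy for $n=3$.

## Appendix A: Proof of Theorem 3 for $n=8,24$

Let $\nu=1$ for $n=8$ and $\nu=2$ for $n=24$. After rescaling, [8] and [9] provide a radial Schwartz function $f$ with
$$f(0)=V_\Lambda,\quad\hat f(0)=V_\Lambda^2,\quad\hat f\ge0,\quad f(r)=-\sin^2(\pi\nu r^2)\,w(r)\ \ (r>1),\tag{14}$$
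where $w$ is continuous and strictly positive.

Poisson summation over $\Lambda$ shows that $f(1)=0$ and that $\hat f$, and hence its gradient, vanishes at the nonzero dual vectors. Differentiating Poisson's formula for $t\Lambda$ at $t=1$ gives $f'(1)=-\kappa$.

Take $\eta=0.01$ and $K>10\kappa+1+\sup|f''|$. Put
$$\psi(r)=-f(r)-\Phi(r-1),\qquad\mathcal L=\{r\ge1:\nu r^2\in\mathbb Z\}.$$
On each bounded part of $[0.99,\infty)$, $\psi(r)$ is at least a positive constant times $\operatorname{dist}(r,\mathcal L)^2$.

Choose a Schwartz function $h\ge0$ with integral 1 such that $\hat h$ is supported where $\hat f\ge V_\Lambda^2/2$. Set $b(z)=V_\Lambda\sum_yh(z-y)-1$. Poisson summation over the period lattice gives
$$NV_\Lambda+\sum_x\sum_{y\ne x}f(|x-y|)=\frac1V\sum_\xi\hat f(\xi)\Big|\sum_xe^{-2\pi i\langle x,\xi\rangle}\Big|^2 .$$
The term $\xi=0$ equals $2NV_\Lambda-V+(V-NV_\Lambda)^2/V$. Parseval's identity and $|\hat h|\le1$ therefore yield
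$$V-NV_\Lambda-\sum_x\sum_{y\sim x}\Phi(s_{xy})\ge\sum_x\sum_{y\ne x}\psi(|x-y|)+\frac12\int_{\rm period}b^2.\tag{15}$$
It suffices to find $T,c'>0$ such that every point of every separated constellation satisfies
$$D_T(x):=\sum_{\substack{y,z\in\mathcal X\cap(x+B_T)\\y\ne z}}\psi(|y-z|)+\int_{x+B_T}b^2\ \ge\ c'\delta_R(x)^2.\tag{16}$$
Indeed, $\sum_xD_T(x)$ is at most a constant, depending on $T$, times the right side of (15).

If (16) fails, there are separated constellations $\mathcal X_k\ni0$ with $D_k(0)<\delta_R(0)^2/k$. A subsequence converges locally to a constellation $\mathcal X$ whose distances lie in $\mathcal L$ and for which $b\equiv0$. The latter property implies that $\mathcal X$ spans $\mathbb R^n$.

We identify $\mathcal X$ by adapting the uniqueness argument of Cohn and Elkies [22]. All squared distances in $\sqrt{2\nu}\,\mathcal X$ are even integers. Hence $\mathcal X$ generates a lattice $\Gamma$ such that $\sqrt{2\nu}\,\Gamma$ is even and integral, and the covolume of $\Gamma$ is at least $V_\Lambda$. Now
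$$1=V_\Lambda\sum_{y\in\mathcal X}h(z-y)\le V_\Lambda\sum_{y\in\Gamma}h(z-y),$$
and the right side has mean at most 1. Thus equality holds everywhere, $\mathcal X=\Gamma$, and $\sqrt{2\nu}\,\Gamma$ is unimodular with minimal squared norm at least $2\nu$. By the uniqueness of the $E_8$ and Leech lattices [3], $\mathcal X$ is ideal.

For large $k$, the mutual distances of the partners of $\Gamma\cap B_R$ in $\mathcal X_k$ differ from their limits by $O(\sqrt{D_k(0)})$. So do the entries of their Gram matrix. Since $\Gamma\cap B_R$ spans $\mathbb R^n$, the partners are within $O(\sqrt{D_k(0)})$ of an orthogonal image of this set. Hence $\delta_R(0)^2\le CD_k(0)$, a contradiction. ∎

## Appendix B: Proof of Theorem 3 for $n=3$

We use the local Kepler inequality near defects and a Taylor expansion of the volume away from them. A slowly varying weight joins the two estimates.

### A. The Hales–Ferguson Inequality

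A packing is *saturated* if no ball can be added. For saturated packings of unit balls, we use the following results from [7, Secs. 1–5]. The equality case is Theorem 1.7 there, and $A$ is defined in Section 5.

**(K1)** There is a function $A$ on the centers with $\operatorname{vol}\Omega(x)+A(x)\ge\sqrt{32}$. The left side is a continuous function of the *decomposition star* at $x$. This is an element of a compact space that records the positions of nearby centers and some discrete data. Wherever this function equals $\sqrt{32}$, the centers within distance $2.51$ form the FCC or HCP kissing pattern.

**(K2)** The function has the form
$$A(x)=\operatorname{vol}\Omega'(x)-\operatorname{vol}\Omega(x)+\sum_{\Gamma\ni x}A_1(\Gamma,x).\tag{17}$$
The sum runs over a family of simplices called the Q-system. Each either has all edges at most $2.51$, or is a *quarter*, with five such edges and a diagonal of length between $2.51$ and $\sqrt8$. The *V-cells* $\Omega'(x)\subset x+B_{2\sqrt3}$ tile space. Up to a null set, a point of $\Omega(x)$ belongs to $\Omega'(x)$ unless its segment to $x$ crosses a *barrier*. A barrier is a triangle of centers with edges at most $2.51$, or a face of a simplex of the Q-system.

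**(K3)** The function $A_1$ is bounded, and $\sum_{x\in\Gamma}A_1(\Gamma,x)=0$. Define
$$\zeta(\Gamma,x)=\frac{\operatorname{sol}(\Gamma,x)}{3\gamma_{\rm oct}}-\operatorname{vol}(\Gamma,x).$$
Here $\operatorname{sol}$ is the solid angle, and $\gamma_{\rm oct}$ is the packing density in a regular octahedron of edge 2. The quantity $\operatorname{vol}(\Gamma,x)$ is the volume of the part of $\Gamma$ nearest to $x$, continued analytically from simplices that contain their circumcenters. Suppose that all edges of $\Gamma$ are at most $2.51$, or that $\Gamma$ is one of four quarters forming an octahedron. Then $A_1(\Gamma,x)$ equals $\zeta(\Gamma,x)$ minus a convex combination of the values $\zeta(\Gamma,y)$, $y\in\Gamma$.

**Lemma 8.** Let $\mathcal X$ be a periodic saturated packing of balls of diameter $1-\eta$, with $\eta\le\epsilon_0$. There are periodic functions $\sigma(x)\ge0$ and $J(x,y)=-J(y,x)$, with $J=0$ for $|x-y|>3$, such that
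$$\operatorname{vol}\Omega(x)=(1-\eta)^3V_\Lambda+\sigma(x)-\sum_yJ(x,y),\qquad|J(x,y)|\le C(\delta_{10}(x)+\eta).\tag{18}$$
Moreover, for all $r,\epsilon>0$ there are $r_1,c_1,\eta_1>0$ such that $\eta\le\eta_1$ and $\delta_r(x)\ge\epsilon$ imply $\sum_{|y-x|\le r_1}\sigma(y)\ge c_1$.

*Proof:* Rescale (K1)–(K3), let $\sigma$ be the excess in (K1), and put
$$\begin{aligned}J(x,y)={}&\operatorname{vol}(\Omega'(x)\cap\Omega(y))-\operatorname{vol}(\Omega'(y)\cap\Omega(x))\\&+\tfrac14\sum_{\Gamma\ni x,y}\big(A_1(\Gamma,x)-A_1(\Gamma,y)\big).\end{aligned}$$
Then $\sum_yJ(x,y)=A(x)$, which gives the identity. As $J$ is bounded, the estimate needs proof only when $\delta=\delta_{10}(x)\le\epsilon_0$.

In that case, each simplex of the Q-system at $x$ is a perturbed regular tetrahedron or one of four quarters of a perturbed regular octahedron. For the regular tetrahedron, the four values of $\zeta$ agree. For a quarter of the regular octahedron of touching balls, they all vanish: at each vertex, the solid angle and the volume are the same fraction, $1/4$ or $1/2$, of their values in the octahedron. Since $\zeta$ is smooth, $A_1=O(\delta+\eta)$.

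Each nearby barrier is a perturbation of a face of a tile, or of half an equatorial square of an octahedron. In a Barlow packing, every point of such a triangle has a nearest center among the triangle's vertices. Hence, for $|y-x|\le3$, a barrier not having $y$ as a vertex misses the convex set $y+(1-C\delta)(\Omega(y)-y)$. Barriers with vertex $y$ obstruct only a null set. Thus $\operatorname{vol}(\Omega(y)\setminus\Omega'(y))=O(\delta)$, which proves (18).

If the last assertion fails, there are packings $\mathcal X_k\ni0$ with $\eta\to0$, $\delta_r(0)\ge\epsilon$, and $\sum_{|y|\le k}\sigma(y)\to0$. Pass to a local limit. By the compactness and continuity in (K1), each of its points has the FCC or HCP pattern. The limit is a Barlow packing, contradicting $\delta_r(0)\ge\epsilon$.

Finally, averaging $\sigma$ and $J$ by an invariant mean on the period lattice ensures periodicity and preserves all these properties. ∎

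### B. Nearly Regular Tiles

We may assume $R\ge10$, and we write $\delta=\delta_R$. Call $x$ a *defect* if $\delta_{R+2}(x)\ge\epsilon$, where $\epsilon$ is small in terms of $R$. Let $\mathcal D$ be the set of defects, and let $D$ be their number per period. The constants $C$ below do not depend on $\epsilon$.

The regular tetrahedron and octahedron are infinitesimally rigid, by the Cauchy–Dehn theorem. Their 6 and 12 edge lengths are therefore smooth local coordinates for their shapes. A perturbed tile with strains at most $s$ in absolute value is thus within $Cs$ of a regular one. Moreover, the isometries that fit two tiles with a common face differ by $O(s)$ on $B_{R+2}$. Passing from tile to tile gives
$$\delta(x)\le C\sum_{|y-x|\le R+3}\ \sum_{z\sim y}|s_{yz}|\qquad(x\notin\mathcal D).\tag{19}$$

A *cell* is a set of four pairwise bonded points, or of six points whose bond graph is octahedral. We use the same symbol for its convex hull. For $x\notin\mathcal D$, the cells at $x$ are the 14 perturbed tiles. They have disjoint interiors and cover $\Omega(x)$, and each is covered by the Voronoi cells of its vertices.

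For a cell $\Gamma$ with $k$ vertices and $e$ edges, let $V_\Gamma$ be the volume of its regular version, namely $\sqrt2/12$ or $\sqrt2/3$. Put
$$m(\Gamma,x)=\operatorname{vol}(\Gamma\cap\Omega(x))-V_\Gamma\Big(\frac1k+\frac3{2e}\sum_{y\in\Gamma,\ y\sim x}s_{xy}\Big).$$
The incidence numbers of the tiling and $\kappa=\sqrt2/8$ give, for $x\notin\mathcal D$,
$$\operatorname{vol}\Omega(x)-V_\Lambda=\kappa\sum_{y\sim x}s_{xy}+\sum_{\Gamma\ni x}m(\Gamma,x).$$
Each cell at such an $x$ satisfies
$$m(\Gamma,y)=O(\delta(x))\quad(y\in\Gamma),\qquad\sum_{y\in\Gamma}m(\Gamma,y)=O(\delta(x)^2).\tag{20}$$
For the second estimate, the derivatives of the volume in the edge lengths are equal at the regular shape, by symmetry. Dilation shows that they equal $3V_\Gamma/e$.

### C. Joining the Estimates

We will take $c$ and $1/K$ small, and $\eta\le1/K$. Adding one point per period then changes the right side of (8) by at most $C(c+1/K)\le V_\Lambda$, while it decreases the left side by $V_\Lambda$. We may therefore assume that $\mathcal X$ is saturated for diameter $1-\eta$.

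For $T\ge R+3$ and small $\chi_0>0$, define
$$\chi(x)=\min\{1,\chi_0e^{\operatorname{dist}(x,\mathcal D)/T}\},$$
with $\chi\equiv1$ if there are no defects. Let $\mathcal N_t$ consist of the points within distance $T\log(1/\chi_0)+t$ of $\mathcal D$, and let $|\mathcal N_t|$ count them per period. If $|x-y|\le R+3$, then $\chi(y)\le3\chi(x)$. If $|x-y|\le3$, then
$$|\chi(x)-\chi(y)|\le\frac CT\chi(x)\mathbf 1_{\mathcal N_3}(x).$$

Apply Lemma 8 with $r=R+2$, and require $\chi_0e^{r_1/T}\le1/2$. Multiply (18) by $1-\chi(x)$, sum, and use the antisymmetry of $J$. This gives
$$\sum_x(1-\chi)(\operatorname{vol}\Omega-V_\Lambda)\ge c_2D-\frac CT\sum_{x\in\mathcal N_3}\chi\delta-C\eta|\mathcal N_3|,\tag{21}$$
where $c_2>0$ depends only on $R$ and $\epsilon$.

Next apply (20) to the cells without a defect. Defects and the cells containing them have weights at most $3\chi_0$. Hence
$$\begin{aligned}\sum_x\chi\,(\operatorname{vol}\Omega-V_\Lambda)\ge{}&\kappa\sum_{x\notin\mathcal D}\chi\sum_{y\sim x}s_{xy}-C\sum_x\chi\delta^2\\&-\frac CT\sum_{x\in\mathcal N_3}\chi\delta-C\chi_0D.\end{aligned}\tag{22}$$

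Add (21) and (22), and note that $\chi_0\Delta_R\le\sum_x\chi\delta^2$. Points within $R+3$ of a defect contribute $O(\chi_0D)$ to the sums involving $\delta$. At all other points, use (19). We obtain, with $C_1=C_1(R)$,
$$\begin{aligned}V-NV_\Lambda-\chi_0\Delta_R\ge{}&(c_2-C\chi_0)D-C\eta|\mathcal N_3|\\&+\sum_{x\notin\mathcal D}\chi\sum_{y\sim x}\Big[\kappa s_{xy}-C_1s_{xy}^2-\frac{C_1}T|s_{xy}|\mathbf 1_{\mathcal N_{R+6}}(x)\Big].\end{aligned}\tag{23}$$

Now fix $\epsilon$ and $T$ so that $C_1\epsilon$ and $C_1/T$ are at most $\kappa/2$. The strains in (23) lie in $[-\eta,\epsilon]$ and have absolute value at most $\epsilon$. Each bracket is therefore nonnegative for $s_{xy}\ge0$, and at least $-2\kappa\eta$ otherwise.

Outside $\mathcal N_{R+6}$ we have $\chi=1$, and the bracket is at least $\Phi(s_{xy})$ if $K\ge C_1$. Inside $\mathcal N_{R+6}$, use $\Phi\le\kappa^2/(4K)$. It follows that
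$$V-NV_\Lambda-\chi_0\Delta_R-\sum_x\sum_{y\sim x}\Phi(s_{xy})\ge(c_2-C\chi_0)D-C\Big(\eta+\frac1K\Big)|\mathcal N_{R+6}|.$$
Fix $\chi_0$ small enough that $C\chi_0\le c_2/2$ and the earlier requirements hold. Then $|\mathcal N_{R+6}|$ is at most a fixed multiple of $D$. Taking $K$ large and then $\eta$ small makes the right side nonnegative. This proves (8) with $c=\chi_0$. ∎

## Appendix C: Pairs Beyond the MED

The remaining proofs require the strains of longer pairs to be expressed through bond strains. Resummations of this kind appear in [17], [18]. We use the parallelogram law. Throughout this appendix, $\mathcal X$ is separated and periodic.

For $r\ge3$, an *$r$-chart* at $x$ is a map $\phi:\Lambda\cap B_r\to\mathcal X$ with $\phi(0)=x$ and $|\phi(v)-x-Uv|\le\epsilon_0$ for some orthogonal $U$. One exists exactly when $\delta_r^*(x)\le\epsilon_0$.

Two $r$-charts at $x$ differ by an element of $\mathcal G$. Indeed, both map $\mathcal M$ onto the points bonded to $x$. The induced permutation of $\mathcal M$ preserves inner products, which lie in $\frac14\mathbb Z$, and so it extends to an element of $\mathcal G$. If two charts agree on $B_t$ for an integer $t\ge1$, their orthogonal maps differ by at most $C\epsilon_0/t$. By separation, they then agree on $B_{2t}\cap B_r$.

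Let $e_v(x)$ be the average of $|\phi(v)-x|^2-|v|^2$ over the $(|v|+3)$-charts at $x$, and let it be zero if there are none.

**Lemma 9.** For $r\ge3$ and $v\in\Lambda\setminus\{0\}$,
$$\Delta_r^*\le Cr^{n+4}\Delta_3^*\tag{24}$$
$$\Big|\sum_xe_v(x)-\frac{2|v|^2}\tau\Sigma\Big|\le C|v|^{n+7}\Delta_3^*.\tag{25}$$

*Proof:* Each $v\in\Lambda\cap B_r$ is a sum $m_1+\dots+m_k$ of $k\le C_2r$ minimal vectors. Let $\mu$ be the maximum of $\delta_3^*$ within distance $2C_2r$ of $x$, and suppose that $\mu\le\epsilon_0$.

Start from $y_0=x$ with an optimal orthogonal map $U_0$, and let $y_{j+1}$ be the partner of $y_j+U_jm_{j+1}$. The points bonded to $y_{j+1}$ are within $2\mu$ of $y_{j+1}+U_j\mathcal M$. Its optimal map can therefore be chosen with $\|U_{j+1}-U_j\|\le C\mu$. Hence $|y_k-x-U_0v|\le Cr^2\mu$, and so $\delta_r^*(x)\le Cr^2\mu$. This bound is trivial if $\mu>\epsilon_0$. Squaring and summing gives (24).

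Put $F(v)=\sum_xe_v(x)$. This function is $\mathcal G$-invariant, hence even, and $F(0)=0$. Let $|v|,|w|\le r$, and let $\phi$ be a $4r$-chart at a point with $\delta_{4r}^*(x)\le\epsilon_0/2$. With $d(z,z')=|\phi(z)-\phi(z')|^2-|z-z'|^2$, Euler's quadrilateral identity reads
$$\begin{aligned}d(0,v+w)+d(v,w)={}&d(0,v)+d(w,v+w)+d(0,w)+d(v,v+w)\\&-|\phi(0)+\phi(v+w)-\phi(v)-\phi(w)|^2.\end{aligned}\tag{26}$$
The last term is $O(\delta_{4r}^*(x)^2)$.

For $z\in\{0,v,w\}$, the shift $\phi(z+\cdot)$ is a $3r$-chart that determines $\phi$. At most $C\Delta_{4r}^*$ points per period have been excluded, and each point has at most $|\mathcal G|$ charts of a given radius. The shifts therefore account for all but $C\Delta_{4r}^*$ of the charts defining $F$. Since $d=O(r)$, summing (26) gives
$$\Pi(v,w):=F(v+w)+F(v-w)-2F(v)-2F(w)=O(r\Delta_{4r}^*).\tag{27}$$

The symmetric function $B(v,w)=\frac12[F(v+w)-F(v)-F(w)]$ satisfies $B(v,-v)=-F(v)$ and
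$$\begin{aligned}&4[B(v+z,w)-B(v,w)-B(z,w)]\\&\qquad=\Pi(v+w,z)+\Pi(v+z,w)-\Pi(v,w-z)-2\Pi(w,z).\end{aligned}$$
Expand $v$ in a fixed lattice basis, using this identity $O(|v|^2)$ times. Then $F(v)$ differs by $O(|v|^3\Delta_{C|v|}^*)$ from the quadratic form determined by the values of $B$ on the basis. Averaging over $\mathcal G$ makes this form a multiple of $|v|^2$.

For $m\in\mathcal M$, transitivity gives $F(m)=2\Sigma/\tau+O(\Delta_4^*)$. This identifies the multiple, and (24) yields (25). ∎

## Appendix D: Proof of Theorem 1

We verify the conditions of Theorem 4 with $\alpha=\rho$ and $R=10$. Let $\varphi_*$ be the value of $\varphi$ at radius $0.55$, and set
$$\varphi_2=\min\{\varphi,\varphi_*\},\qquad\varphi_1=\varphi-\varphi_2,\qquad q(r)=\int_{z_1>r/2}\varphi_1(z)\,dz.$$
Then
$$-q'(r)=\frac12\int_{z_1=r/2}\varphi_1,\qquad q''(r)=\frac{\rho r}8\int_{z_1=r/2,\ |z|<0.55}\varphi\ \ge0.$$
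For $|r-1|\le1/\rho$, both integrals are asymptotic to $\sqrt{\rho/2\pi}\,e^{-\rho r^2/8}$. Thus $a$ is of order $\sqrt\rho\,e^{-\rho/8}$, and $q''\ge c_0\rho a$ there. The integral, supremum, and Lipschitz constant of $\varphi_2$ are all $O(\theta)$, where $\theta=e^{-0.15\rho}=o(a)$. In particular, $q(1)\sim Q(\sqrt\rho/2)=o(a)$.

Let $\mathcal X$ be separated. In $x+B_{0.55}$, the complement of $\Omega(x)$ is a union of caps, one for each bond. These caps are disjoint, because three points at mutual distances at least $0.99$ do not fit in a ball of radius $0.55<0.99/\sqrt3$. Therefore $S_\Lambda=\tau q(1)+O(\theta)$, and
$$S(x)-S_\Lambda=\sum_{y\sim x}q(|x-y|)-\tau q(1)-I(x),\qquad I(x)=\int_{\Omega(x)-x}\varphi_2-\int_{\Omega_\Lambda}\varphi_2,\tag{28}$$
where $\Omega_\Lambda$ is the lattice cell. This proves (a). Condition (b) follows from $S(x)\ge Q(\sqrt\rho\,|x-y|/2)$. For (c), we expand $I(x)$.

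**Lemma 10.** Let $\delta=\delta_{10}(x)\le\epsilon_0$, let $P$ attain (5), and write the partner of $x+v$ as $x+v+u_v$. Let $F_v$ be the intersection of the Voronoi cells of $0$ and $v$ in $P$. Then
$$I(x)=\sum_{v\in P,\ 0<|v|\le3}\ \int_{F_v}\frac{\langle v-z,u_v\rangle}{|v|}\varphi_2(z)\,dz+O(\theta\delta^2),\tag{29}$$
where the integrals are $(n-1)$-dimensional.

*Proof:* By Example 1, the cell of $P$ may replace $\Omega_\Lambda$ in (28). The perturbed cell lies in $B_1$ and is defined by
$$\langle z,v\rangle-|v|^2/2\le\langle v-z,u_v\rangle+|u_v|^2/2,\qquad0<|v|\le3.$$
Within $B_1$, each constraint changes only in a slab of width $O(\delta)$. The unperturbed hyperplanes are distinct, so the pairwise intersections of these slabs have volume $O(\delta^2)$. Up to such intersections, the cell changes by a layer over each $F_v$, of signed height $\langle v-z,u_v\rangle/|v|+O(\delta^2)$. Across this layer, $\varphi_2$ varies by $O(\theta\delta)$. ∎

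Put $m_v=\int_{F_v}\varphi_2=O(\theta)$. If $F_v$ is symmetric about $v/2$, its term in (29) is
$$\frac{m_v\langle v,u_v\rangle}{2|v|}=\frac{m_v}{4|v|}\big(|v+u_v|^2-|v|^2\big)+O(\theta\delta^2).$$
All facets of a lattice cell have this symmetry. For $n=8,24$, it follows that
$$I(x)=\sum_{0<|v|\le3}\frac{m_v}{4|v|}e_v(x)+O(\theta\delta_{10}(x)^2).$$
This also holds when $\delta_{10}(x)>\epsilon_0$, since every term is then $O(\theta)$. Lemma 9 gives
$$\sum_xI(x)=\beta\Sigma+O(\theta\Delta_{10}),\qquad\beta=O(\theta).\tag{30}$$

For $n=3$, Example 1 shows that all twelve facets have the same value $m_v=m$, in both types of cell. The only facets without central symmetry are the six trapezoids belonging to the in-layer bonds of an HCP point.

Call a triangle of bonds a *waist* if two further points are bonded to all its vertices. An FCC point lies in no waist. An HCP point lies in three, and each of its in-layer bonds belongs to exactly one. Let $t_v$ be the unit vector in the layer that is perpendicular to $v$ and points into that waist. The symmetries of the HCP pattern give
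$$\int_{F_v}(z-v/2)\varphi_2(z)\,dz=\gamma t_v$$
with a common $\gamma=O(\theta)$. To first order, a waist with edges $v,w$ changes its angle at $x$ by $-\langle t_v,u_v\rangle-\langle t_w,u_w\rangle$. Hence
$$I(x)=\frac m2\sum_{y\sim x}s_{xy}+\gamma\sum_{\text{waists at }x}\Big(\text{angle at }x-\frac\pi3\Big)+O(\theta\delta_{10}(x)^2).$$
Again this holds at all points. The angles of a triangle add up to $\pi$, so the middle term cancels in $\sum_x$. Thus (30) holds for $n=3$ as well.

Equations (28) and (30) prove (c). Theorem 4, Lemma 5, and Example 1 complete the proof. ∎

## Appendix E: Proof of Theorem 2

Here $\delta^*=\delta$ and $\alpha=\rho$. Let $q(r)=h(\rho r^2)$ be the conditional entropy of two equally likely points at distance $r$. Rescaling at their decision boundary, as in [1], gives
$$h(t)=\frac{e^{-t/8}}{\sqrt{2\pi t}}\int_{\mathbb R}e^{-\lambda^2/(2t)}e^{-\lambda/2}\log(1+e^\lambda)\,d\lambda.\tag{31}$$
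By dominated convergence, the integral tends to $2\pi$ and its first two derivatives tend to zero. Thus
$$h^{(j)}(t)\sim(-1/8)^j\,\pi Q(\sqrt t/2),\qquad j=0,1,2.$$
The cases $j=0,1$ are the binary cases of [1, Theorems 1 and 2]. For large $\rho$, $q$ is therefore convex and meets the requirements on $q$ in (a), with $a$ of order $\sqrt\rho\,e^{-\rho/8}$. Condition (b) follows from $H(x)\ge q(|x-y|)$ and the monotonicity of $h$.

We use the identities
$$\mathbb E L(y)^{1/2}=e^{-\rho|y|^2/8},\qquad\mathbb E\big(L(y)L(z)\big)^{1/3}=e^{-\rho(|y|^2+|z|^2+|y-z|^2)/18}.\tag{32}$$
We also use $\log(1+L)\le L^{1/2}$ and
$$0\le\sum_i\log(1+L_i)-\log\Big(1+\sum_iL_i\Big)\le3\sum_{i<j}(L_iL_j)^{1/3},$$
which follows by induction from $\log(1+t)\le3t^{1/3}$. These show that Lemma 5 applies to $H$. For separated constellations, they also give
$$H_\Lambda=\tau q(1)+O(e^{-0.15\rho}),\qquad H(x)\ge\sum_{y\sim x}q(|x-y|)-Ce^{-0.15\rho}.\tag{33}$$
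This completes (a).

For (c), consider displacements $|u_v|\le|v|/200$, indexed by $v\in\Lambda\setminus\{0\}$. Put $L_v=L(v+u_v)$ and
$$\Psi=\log\Big(1+\sum_vL_v\Big)-\sum_{v\in\mathcal M}\log(1+L_v),\qquad\mathcal R(u)=\mathbb E\Psi.$$
Let $\pi_v=L_v/(1+L_v)$. Define $\omega_v=\pi_v$ for $v\notin\mathcal M$, and $\omega_v=\pi_v\sum_{w\ne v}\pi_w$ for $v\in\mathcal M$. Differentiation in the variables $\log L_v$ shows that
$$|\partial_v\Psi|\le\omega_v,\qquad\sum_w|\partial_v\partial_w\Psi|\le2\omega_v.$$
Along the segment $tu$, the second derivative of $\Psi$ is consequently bounded by
$$C\rho^2\sum_v\omega_v(|Z|^2+|v|^2)|u_v|^2.$$

Use $\pi_v\le L_v^{1/2}$ for $v\notin\mathcal M$, and $\pi_v\pi_w\le(L_vL_w)^{1/3}$ for $v,w\in\mathcal M$. Inserting $|Z|^2$ in (32) only introduces polynomial factors. Since $|v|^2\ge3/2$ outside $\mathcal M$, for large $\rho$ we get
$$\rho^2\,\mathbb E\big[\omega_v(|Z|^2+|v|^2)\big]\le C\theta_v,\qquad\theta_v=e^{-0.15\rho-|v|^2}.$$

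At $u=0$, the gradient in $u_v$ of the expected first logarithm is
$$\rho\int\frac{\varphi(z)\varphi(z-v)}{\sum_{w\in\Lambda}\varphi(z-w)}(z-v)\,dz.$$
The substitution $z\mapsto v-z$ shows that it is parallel to $v$. So are the gradients of the pair terms. Taylor's formula therefore gives
$$\mathcal R(u)=\mathcal R(0)+\sum_vc_v\big(|v+u_v|^2-|v|^2\big)+O\Big(\sum_v\theta_v|u_v|^2\Big),\tag{34}$$
where $c_v$ is $\mathcal G$-invariant and $|c_v|\le C\theta_v$.

Suppose that $x$ has a 4-chart $\phi$, with optimal orthogonal map $U$, and extend it to every radius for which a chart exists. Put $u_v=U^{-1}(\phi(v)-x)-v$ if there is a $(|v|+3)$-chart, and $u_v=0$ otherwise. Comparing optimal maps on $\mathcal M$ gives $|u_v|\le C|v|\delta_{|v|+3}(x)$. Our choice of $\epsilon_0$ ensures $|u_v|\le|v|/200$.

In (3), discard all points except those supplied by the charts, and then insert the missing lattice points. Inserting $v$ increases the cost by at most $e^{-\rho|v|^2/8}\le C\theta_v\delta_{|v|+3}(x)^2$. By (34),
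$$H(x)-H_\Lambda\ge\sum_{y\sim x}q(|x-y|)-\tau q(1)+\sum_vc_ve_v(x)-C\sum_v\theta_v|v|^2\delta_{|v|+3}(x)^2.$$
For points without a 4-chart, the same inequality follows from (33). Summing over $x$ and applying Lemma 9 proves (c), because $\sum_v|v|^{n+7}\theta_v=o(a)$. Theorem 4 and Lemma 5 finish the proof. ∎

## Appendix F: Proof of Theorem 6

Take $q(r)=W(r^2)$, so that $a=2\alpha W(1)$. Conditions (a) and (b) are immediate for both potentials, and Lemma 5 applies for large $\alpha$. The function $W$ is convex, and $b=-W'$ satisfies $0<b\le\alpha W$ on $[1,\infty)$.

Let $\mathcal X$ be separated and periodic. Besides bonds, we retain three disjoint classes of ordered pairs. All other terms are nonnegative and may be discarded.

*1) Squared distance in $[2.6,2.7]$.* Let $M$ be the number of these pairs per period. They contribute at least $W(2.7)M$. Moreover,
$$\Delta_3^*\le C(\Delta_{10}+M).\tag{35}$$
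To see this, suppose that $\delta_{10}(x)\le\epsilon_0$, with optimal Barlow packing $P$. If no HCP layer plane meets $B_3$, then $\delta_3^*(x)\le\delta_{10}(x)$. Otherwise, $P\cap B_6$ contains two tetrahedra with a common face. Their apices have squared distance $8/3$, so their partners form a pair of this class. Each pair is used by boundedly many $x$, and at most $C\Delta_{10}$ points have $\delta_{10}(x)>\epsilon_0$.

*2) Squared distance in $[1.9,2.1]$.* A point with $\delta_{10}(x)\le\epsilon_0$ starts six such pairs, which are the diagonals of its octahedral cells. Each of its bonds lies in two of these cells. Applying Euler's identity to the three equatorial quadrilaterals of a cell gives
$$2\sum_{\rm diagonals}(|x-y|^2-2)\le\sum_{\rm edges}(|x-y|^2-1).$$
Summing over cells shows that the sum of $|x-y|^2-2$ over this class is at most $2\Sigma+C\Delta_{10}$. By convexity, the class contributes at least
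$$6NW(2)-2b(2)\Sigma-C\alpha W(2)\Delta_{10}.$$

*3) Squared distance above $2.7$.* At each $x$, choose compatible charts $\phi$. Retain the points $\phi(v)$ with $|v|^2\ge3$ for which a $(|v|+3)$-chart exists. These points are distinct and belong to this class. For each $v$, at most $C\Delta_{|v|+3}^*$ points per period lack the chart. By convexity and $\mathcal G$-invariance, the contribution is at least
$$\sum_{|v|^2\ge3}\Big[(N-C\Delta_{|v|+3}^*)W(|v|^2)-b(|v|^2)\sum_xe_v(x)\Big].$$
For large $\alpha$, both potentials satisfy $\sum_{|v|^2\ge3}|v|^{10}W(|v|^2)\le CW(3)$. By Lemma 9 and (35), the contribution is therefore at least
$$N\sum_{|v|^2\ge3}W(|v|^2)-\frac\Sigma6\sum_{|v|^2\ge3}|v|^2b(|v|^2)-C\alpha W(3)(\Delta_{10}+M).$$

Now put $\beta=\frac16\sum_{|v|>1}|v|^2b(|v|^2)=o(a)$. Since $\alpha W(2)=o(a)$ and $\alpha W(3)=o(W(2.7))$, adding the three bounds gives
$$\begin{aligned}\sum_x(E(x)-E_\Lambda)\ge{}&\sum_x\Big(\sum_{y\sim x}q(|x-y|)-12q(1)\Big)-\beta\Sigma\\&-o(a)\Delta_{10}+\tfrac12W(2.7)M.\end{aligned}\tag{36}$$
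This proves (c), so Theorem 4 and Lemma 5 give the lower bounds.

A periodic constellation attaining equality is a Barlow packing, by Theorem 4. For such a packing, (36) forces $M=0$. It then has no HCP layer, and is the FCC lattice. ∎
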